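\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\cc}{{\mathfrak c}}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]

\begin{document}

\title[Derivations and Kadison-Kastler Stability]{Unbounded Derivations and Kadison-Kastler Stability of Separable C$^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We use approximately inner unbounded derivations to decide which separable C$^*$-algebras are unitarily conjugate to all sufficiently close algebras in every faithful representation: they are exactly the algebras of type I. In particular, the spatial Kadison-Kastler conjecture fails for the CAR algebra on a Hilbert space of dimension continuum. We also show that, on a separable Hilbert space, every separable algebra not of type I has arbitrarily close copies onto which all isomorphisms are at distance $2$ from the identity. This answers a question going back to Phillips and Raeburn.
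\end{abstract}

\maketitle

\section{Introduction}

The perturbation theory of operator algebras began in 1972, when Kadison and Kastler \cite{KK} conjectured that two algebras whose unit balls are sufficiently close must be unitarily conjugate. For C$^*$-algebras, early positive results covered separable AF algebras \cite{PR1}, \cite{Ch} and algebras with continuous trace \cite{PR2}. Christensen, Sinclair, Smith, White and Winter \cite{CSSWW} later proved the conjecture for all separable nuclear algebras acting on separable Hilbert spaces. On the negative side, Choi and Christensen \cite{CC} found close nonseparable algebras which are not isomorphic, and Johnson \cite{J} found close copies of $C[0,1]\otimes\mathcal K$ with no isomorphism near the identity. Two recent preprints establish the conjecture for von Neumann algebras \cite{O1} and construct close separable C$^*$-algebras which are not conjugate \cite{O2}. The latter act on separable Hilbert spaces, so they cannot be nuclear.

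Following the terminology of \cite{CCSSWW}, call a C$^*$-algebra Kadison-Kastler stable if there is a $\gamma>0$ such that, in every faithful representation, it is unitarily conjugate to each C$^*$-algebra within distance $\gamma$. We put no restriction on the Hilbert space. The conjecture as formulated in \cite{CCSSWW} was that separable C$^*$-algebras are stable. After \cite{O2} the problem is to determine which of them are.

The main result of this paper, Theorem \ref{main}, solves that problem: a separable C$^*$-algebra is Kadison-Kastler stable if and only if it is of type I. For type I algebras $\gamma=10^{-14}$ works. Every other separable algebra has a faithful representation, on a Hilbert space of dimension $\cc=2^{\aleph_0}$, in which it is a limit of isomorphic algebras that have the same weak closure but are not conjugate to it. Thus the UHF, Bunce-Deddens, irrational rotation and Cuntz algebras are all counterexamples. It follows that separability of the Hilbert space cannot be removed from the conjugacy theorem of \cite{CSSWW}. The same applies to the conjugacy theorems for AF algebras, which are often quoted without this hypothesis.

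Our second result, Theorem \ref{far}, concerns separable Hilbert spaces. Whether close AF algebras admit an isomorphism uniformly close to the identity was left undecided in \cite{PR1}, and McKenney and Vignati \cite{MV} record it as open since then. We show that it fails for every separable algebra not of type I, in every faithful representation on a separable space. Moreover, Johnson's lower bound $1/70$ is replaced for these algebras by the largest possible value, $2$.

Our explicit example in Section 3 builds on the work of Klimek, McBride, Rathnayake, Sakai and Wang \cite{KMRSW}. They write an invariant derivation of a Bunce-Deddens algebra as the commutator with a possibly unbounded diagonal operator whose increment is a continuous function on the odometer, and they show that it is approximately inner when the increment has mean zero. We allow the increment one discontinuity. The derivation is still a limit of commutators with bounded operators, and those operators stay within a fixed distance of the algebra. The resulting flow therefore moves the algebra only slightly, while the discontinuity prevents the motion from being undone. In a general algebra we build such derivations from excision of pure states \cite{AAP} and quasicentral approximate units \cite{Ar}. Our use of unique extensions of pure states is in the spirit of \cite{AS}. The obstruction in Proposition \ref{obstruction} was suggested by Sakai's theorem on derivations of simple algebras \cite{S}, and Proposition \ref{moved} by Kishimoto's work on outer automorphisms \cite{Ki}.

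\section{Definitions, notation and preliminaries}

This section fixes conventions and collects the tools common to both of our constructions. Ideals are closed and two-sided, homomorphisms preserve adjoints, and ucp means unital completely positive. Standard facts, including Kadison's transitivity theorem and the properties of multiplicative domains, can be found in \cite{P} and \cite{BO}.

\subsection{Close algebras}
For C$^*$-subalgebras $A,B$ of a common C$^*$-algebra, $d(A,B)$ is the Hausdorff distance between their closed unit balls, and
\[d_{cb}(A,B)=\sup_n d(M_n(A),M_n(B)).\]
Applying a representation does not increase these distances.

\begin{defin}
A C$^*$-algebra $A$ is {\it Kadison-Kastler stable} if there is a $\gamma>0$ with the following property. If $\rho$ is a faithful representation of $A$ on any Hilbert space $\HH$, and $B\subseteq\BB(\HH)$ is a C$^*$-algebra with $d(\rho(A),B)<\gamma$, then $u\rho(A)u^*=B$ for some unitary $u$ on $\HH$.
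\end{defin}

For bounded self-adjoint $x,y$, Duhamel's formula gives the estimates:
\begin{align}
\|(e^{it(x+y)}-e^{itx})\zeta\|&\leq |t|\sup_{|s|\leq|t|}\|ye^{isx}\zeta\|,\label{duh1}\\
\|\Ad e^{it(x+y)}(a)-\Ad e^{itx}(a)\|&\leq |t|\sup_{|s|\leq|t|}\|[y,\Ad e^{isx}(a)]\|.\label{duh2}
\end{align}
The next lemma is the source of all our close algebras.

\begin{lem}\label{close}
Let $A$ be a C$^*$-subalgebra of a unital C$^*$-algebra $D$, let $\beta$ be an automorphism of $D$, and let $t>0$. Suppose that $x_k\in D$ are self-adjoint and:
\begin{enumerate}[(i)]
\item $\beta^{\pm1}(a)=\lim_k\Ad e^{\pm itx_k}(a)$ in norm for every $a\in A$,
\item for all $k$ and $\epsilon>0$ there is a $c\in A+\C1$ with $0\leq x_k-c\leq 1+\epsilon$.
\end{enumerate}
Then $d_{cb}(A,\beta(A))\leq t$.
\end{lem}

\begin{proof}
With $c$ as in (ii) we have $\|[x_k-c,b]\|\leq(1+\epsilon)\|b\|$ for all $b\in D$. By \eqref{duh2}, a contraction $a\in A$ satisfies:
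\[\|\Ad e^{\pm itx_k}(a)-\Ad e^{\pm itc}(a)\|\leq(1+\epsilon)t.\]
Since $\Ad e^{\pm itc}(a)\in A$, both $\beta(a)$ and $\beta^{-1}(a)$ have distance at most $t$ from the unit ball of $A$. Applying $\beta$ to the second statement shows that $a$ has distance at most $t$ from the unit ball of $\beta(A)$. The same argument applies to matrices.
\end{proof}

\subsection{Pure states}
Let $A$ be separable. Write $\tilde A$ for its unitization, with $\tilde A=A$ if $A$ is unital, and put $M=\tilde A^{**}$. States and nondegenerate representations of $A$ are extended to $\tilde A$, and then normally to $M$, without change of notation. For an irreducible representation $\sigma$ on $\HH_\sigma$ and a unit vector $\xi$ we put $\omega_{\sigma,\xi}(x)=\langle\sigma(x)\xi,\xi\rangle$. In the norm of $A^*$, inequivalent pure states are at distance $2$, while:
\begin{equation}\label{statedist}
\|\omega_{\sigma,\xi}-\omega_{\sigma,\zeta}\|=2\sqrt{1-|\langle\xi,\zeta\rangle|^2}.
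\end{equation}
In particular, if $\sigma,\sigma'$ are irreducible on the same space and $\|\sigma-\sigma'\|<2$ on $A$, then there is a unitary $v$ with:
\begin{equation}\label{nearrep}
\sigma'=\Ad v\circ\sigma\quad\textrm{and}\quad\inf_{\|\zeta\|=1}|\langle v\zeta,\zeta\rangle|>0.
\end{equation}

Suppose a state $\psi$ of a C$^*$-algebra containing $\tilde A$ unitally agrees with $\omega_{\sigma,\xi}$ on $A$. Compressing its GNS representation to the cyclic subspace of $\tilde A$ gives a ucp map $\Phi$ into $\BB(\HH_\sigma)$ such that:
\begin{equation}\label{compress}
\Phi|_{\tilde A}=\sigma\quad\textrm{and}\quad\psi=\langle\Phi(\cdot)\xi,\xi\rangle.
\end{equation}

\begin{defin}
For an irreducible $\sigma$, let $R_\sigma$ be the set of all $x\in M$ such that, for every ucp map $\Phi:M\to\BB(\HH_\sigma)$ equal to $\sigma$ on $A$, the element $x$ is in the multiplicative domain of $\Phi$ and $\Phi(x)=\sigma(x)$.
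\end{defin}

The maps $\Phi$ here need not be normal. The set $R_\sigma$ is a C$^*$-algebra containing $\tilde A$. By \eqref{compress}, every state $\psi$ of $M$ satisfies:
\begin{equation}\label{unique}
\psi=\omega_{\sigma,\xi}\textrm{ on }A\quad\Longrightarrow\quad\psi=\omega_{\sigma,\xi}\textrm{ on }R_\sigma.
\end{equation}

We say that $e\in\tilde A$, $0\leq e\leq1$, {\it peaks} at a pure state $\omega$ if $\omega$ is the only state of $\tilde A$ with value $1$ at $e$. Such elements exist. Indeed, take $e=1-\sum_{n\geq1}2^{-n}l_n^*l_n$, with $\{l_n\}$ dense in the unit ball of the left kernel $L$ of $\omega$, and use $\ker\omega=L+L^*$.

A function $g:[0,1]\to[0,1]$ is called {\it admissible} if it is continuous on $[0,1)$ and $g(1)=0$. Then $g(e)\in M$ and $g(e)(1-e)\in\tilde A$.

\begin{lem}\label{excision}
Suppose $e$ peaks at $\omega=\omega_{\sigma,\xi}$, and let $p$ be the projection onto $\C\xi$.
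\begin{enumerate}[(i)]
\item If $g$ is admissible and $\tau$ is irreducible and not equivalent to $\sigma$, then $g(e)\in R_\tau$.
\item If $g_m$ are admissible and $g_m$ vanishes on $[0,1-1/m]$, then for finitely many $b_i,c_i\in R_\sigma$ we have:
\[\limsup_{m\to\infty}\Big\|\sum_ib_ig_m(e)c_i^*\Big\|\leq\Big\|\sum_i\sigma(b_i)\,p\,\sigma(c_i)^*\Big\|.\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi$ be a ucp map on $M$ equal to $\tau$ on $A$. Then:
\[\Phi(g(e))\tau(1-e)=\Phi(g(e)(1-e))=\tau(g(e))\tau(1-e).\]
Since $\omega$ is not a vector state of $\tau$, the operator $\tau(1-e)$ is injective, and so has dense range. Hence $\Phi(g(e))=\tau(g(e))$. The same holds for $g^2$, which proves (i).

For (ii), let $q_m\in M$ be the spectral projection of $e$ for $[1-1/m,1)$. If $\psi_m$ are states of $M$ with $\psi_m(q_m)=1$, then each of their weak$^*$ cluster points has value $1$ at $e$, so it equals $\omega$ on $R_\sigma$ by \eqref{unique}. Considering real and imaginary parts, we obtain:
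\begin{equation}\label{exc}
\|q_m(x-\omega(x))q_m\|\to0,\qquad x\in R_\sigma.
\end{equation}
In particular $\|bq_m\|\to0$ if $b\in R_\sigma$ and $\sigma(b)\xi=0$.

By Kadison's transitivity theorem, choose $s_1,\ldots,s_n\in A$ such that the vectors $\sigma(s_j)\xi$ form an orthonormal basis for the span of all $\sigma(b_i)\xi$ and $\sigma(c_i)\xi$. Let $T$ be the matrix of $\sum_i\sigma(b_i)p\sigma(c_i)^*$ in this basis. Since $g_m(e)=q_mg_m(e)q_m$, we can replace each $b_i$ and $c_i$ by the corresponding linear combination of the $s_j$, with an error tending to zero. This gives:
\[\sum_ib_ig_m(e)c_i^*=S_m\big(T\otimes g_m(e)\big)S_m^*+o(1),\qquad S_m=(s_1q_m,\ldots,s_nq_m).\]
By \eqref{exc} we have $\|S_m^*S_m-1\otimes q_m\|\to0$, and (ii) follows.
\end{proof}

\subsection{An obstruction}
The following proposition detects a discontinuity that recurs arbitrarily near a given pure state. In it, $\omega_\zeta$ denotes the vector state of a unit vector $\zeta$.

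\begin{prop}\label{obstruction}
Let $A,B\subseteq\BB(\HH)$ be separable irreducible C$^*$-algebras, let $\xi\in\HH$ be a unit vector, and let $\lambda\neq1$ be a number of modulus one. Assume that:
\begin{enumerate}[(a)]
\item every ucp map of $\BB(\HH)$ into itself that fixes $A$ pointwise also fixes $B$ pointwise.
\end{enumerate}
Assume also that there are ucp maps $\Psi_k^\pm:\BB(\HH)\to\BB(\HH_k)$, unitaries $w_k$ on $\HH_k$, and unit vectors $\xi_k,\eta_k\in\HH_k$, such that:
\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item $\Psi_k^-$ restricts to irreducible representations of $A$ and of $B$, while $\Psi_k^+=\Psi_k^-$ on $A$ and $\Psi_k^+=\Ad w_k\circ\Psi_k^-$ on $B$,
\item $\omega_{\xi_k}\circ\Psi_k^-$ and $\omega_{\eta_k}\circ\Psi_k^-$ converge to $\omega_\xi$ pointwise on $A$,
\item $\|w_k\xi_k-\lambda\xi_k\|\to0$ and $\|w_k\eta_k-\eta_k\|\to0$.
\end{enumerate}
Then for every unitary $v$ with $vAv^*=B$, and every weak$^*$ neighborhood $O$ of $\omega_\xi$ in the state space of $A+\C1$, we have:
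\[\inf\{|\langle v\zeta,\zeta\rangle|:\ \|\zeta\|=1,\ \omega_\zeta\in O\}=0.\]
\end{prop}

\begin{proof}
Suppose the infimum is $\kappa>0$. Let $\mathcal E$ be the set of states of $\BB(\HH)$ which agree with $\omega_\xi$ on $A$.

We first show that $|\psi(v)|\geq\kappa$ for $\psi\in\mathcal E$. Let $e\in A+\C1$ peak at $\omega_\xi$. By compactness there is an $\epsilon>0$ such that $O$ contains every state with value at least $1-\epsilon$ at $e$. Let $q$ be the spectral projection of $e$ for $[1-\epsilon,1]$. The numerical range of $qvq$ on $q\HH$ consists of numbers of modulus at least $\kappa$. It is convex by the Toeplitz-Hausdorff theorem, so its closure contains the value at $qvq$ of every state of $\BB(q\HH)$. Since $\psi(q)=1$, the claim follows.

Next we show that $\psi(v)$ does not depend on $\psi\in\mathcal E$. By \eqref{compress}, $\psi=\omega_\xi\circ\Phi$ for a ucp map $\Phi$ fixing $A$, and hence $B$. Both algebras lie in its multiplicative domain. Put $\theta(a)=vav^*$. Applying $\Phi$ to $va=\theta(a)v$ shows that $v^*\Phi(v)$ commutes with $A$. Thus $\Phi(v)=\mu v$ with $|\mu|\leq1$. The Ces\`aro means $\frac1n\sum_{j<n}\omega_\xi\circ\Phi^j$ belong to $\mathcal E$, and if $\mu\neq1$ their values at $v$ tend to zero. Hence $\mu=1$, and:
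\[\psi(v)=z:=\langle v\xi,\xi\rangle\neq0\quad\textrm{for all }\psi\in\mathcal E.\]

Now put $v_k^\pm=\Psi_k^\pm(v)$. By (b) and (c), all cluster points of $\omega_{\xi_k}\circ\Psi_k^\pm$ and $\omega_{\eta_k}\circ\Psi_k^\pm$ lie in $\mathcal E$. Therefore:
\begin{equation}\label{four}
\langle v_k^\pm\xi_k,\xi_k\rangle\to z\quad\textrm{and}\quad\langle v_k^\pm\eta_k,\eta_k\rangle\to z.
\end{equation}
Applying $\Psi_k^\pm$ to $va=\theta(a)v$, we see that both $v_k^-$ and $w_k^*v_k^+$ intertwine the irreducible representations $\Psi_k^-|_A$ and $\Psi_k^-\circ\theta$. For large $k$ we have $\|v_k^-\|\geq|z|/2$, so Schur's lemma gives:
\[v_k^+=\mu_kw_kv_k^-,\qquad|\mu_k|\leq2/|z|.\]
By (d), the first half of \eqref{four} implies $\mu_k\lambda\to1$, and the second half implies $\mu_k\to1$. This contradicts $\lambda\neq1$.
\end{proof}

\section{Invariant derivations in Bunce-Deddens algebras}

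We begin with a case in which everything is explicit. It is not needed for the later proofs, but it illustrates them.

We use the setting of \cite{KMRSW}. Let $N$ be an infinite supernatural number, and let $1=n_0<n_1<\cdots$ be integers with $n_j\mid n_{j+1}$ and least common multiple $N$. The compact group $\Z/N\Z=\varprojlim\Z/n_j\Z$ contains $\Z$ as a dense subgroup. On $\ell^2(\Z)$, with basis $\{E_l\}$, put $VE_l=E_{l+1}$ and $\LL E_l=lE_l$. The Bunce-Deddens algebra $B(N)$ is generated by $V$ and the operators $f(\LL)$ with $f\in C(\Z/N\Z)$. It acts irreducibly.

Fix $z\in\Z/N\Z$ which is not an integer. For $y\neq z$ let $g(y)\in\{0,1\}$ be the parity of the largest $j$ with $y\equiv z\pmod{n_j}$, and put $g(z)=0$. The function $g$ is locally constant away from $z$, and takes both values at integers arbitrarily near $z$. Let $C$ be its Haar integral, and define $\eta:\Z\to\mathbb R$ by:
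\[\eta(0)=0,\qquad\eta(l+1)-\eta(l)=g(l)-C.\]
The derivation $[\eta(\LL),\,\cdot\,]$ generates the automorphisms $\Ad e^{it\eta(\LL)}$ of $\BB(\ell^2(\Z))$. They fix the diagonal operators and send $V$ to $Ve^{it(g(\LL)-C)}$, so they carry $B(N)$ onto:
\[B_t=\mathrm C^*\big(Ve^{itg(\LL)},\ f(\LL):f\in C(\Z/N\Z)\big).\]

\begin{theo}
For $0<t<1$ we have $d_{cb}(B(N),B_t)\leq t$, and every isomorphism of $B(N)$ onto $B_t$ is at distance $2$ from the inclusion map of $B(N)$.
\end{theo}

\begin{proof}
For $m=n_k$ consider the following Ces\`aro mean of partial sums of $-g$:
\[x_k(y)=-\sum_{j=0}^{m-1}\Big(1-\frac{j+1}m\Big)g(y+j).\]
Its increment is:
\[x_k(y+1)-x_k(y)=g(y)-\frac1m\sum_{j=0}^{m-1}g(y+j).\]
The function $g$ is constant on all residue classes modulo $m$ except that of $z$, so the last average is within $1/m$ of $C$. Thus $\Ad e^{\pm itx_k(\LL)}$ converges to $\Ad e^{\pm it\eta(\LL)}$ on the generators of $B(N)$, and hence on $B(N)$. For each $y$, exactly one of $y,\ldots,y+m-1$ is in the class of $z$. It follows that $x_k$ is a continuous function plus a function with values in $[-1,0]$. Lemma \ref{close} now gives the distance estimate.

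By \eqref{nearrep} it remains to verify the hypotheses of Proposition \ref{obstruction}. We take $\xi=E_0$ and $\lambda=e^{it}$, and write $G$ for the projection $g(\LL)$. If $f$ is continuous and vanishes only at $z$, then $Gf(\LL)\in B(N)$ and $f(\LL)$ has dense range. So a ucp map fixing $B(N)$ fixes $G$, and hence fixes $\mathrm C^*(B(N),G)\supseteq B_t$. This is (a).

Choose integers $l_n^\pm\to z$ with $g(l_n^+)=1$ and $g(l_n^-)=0$. Let $\Psi^\pm(T)$ be the weak limit of $V^{-l_n^\pm}TV^{l_n^\pm}$ along a free ultrafilter. On $\mathrm C^*(B(N),G)$ these are $*$-strong limits, so they are multiplicative there. With $P_0$ the projection onto $\C E_0$, and $f$ continuous, we have:
\[\begin{aligned}
\Psi^\pm(V)&=V,&\Psi^\pm(f(\LL))&=f(z+\LL),\\
\Psi^-(G)&=g(z+\LL),&\Psi^+(G)&=g(z+\LL)+P_0.
\end{aligned}\]
Define $wE_l=e^{it}E_l$ for $l>0$ and $wE_l=E_l$ for $l\leq0$. Then $wVw^*=Ve^{itP_0}$, so (b) holds with $\Psi_k^\pm=\Psi^\pm$ and $w_k=w$. Finally, choose $0<m_k\leq n_k$ with $z+m_k\equiv0\pmod{n_k}$. The vectors $\xi_k=E_{m_k}$ and $\eta_k=E_{m_k-n_k}$ satisfy (c) and (d).
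\end{proof}

\section{Derivations in general algebras}

Throughout this section $A$ is a separable C$^*$-algebra which is not of type I. The singular orbit of the previous section will be replaced by a sequence of irreducible representations, and the Ces\`aro weights by quasicentral operators of finite rank.

\subsection{Choice of representations}
By Glimm's theorem \cite{G}, $A$ has an irreducible representation $\pi_0$ whose image contains no nonzero compact operator. Put $Q=\pi_0(\tilde A)$. We regard states and representations of $Q$ as states and representations of $\tilde A$. Faithful irreducible representations of $Q$ are irreducible on $A$. Their images contain no nonzero compact operators, because $Q$ has no ideal isomorphic to an algebra of compact operators. By Glimm's lemma \cite[Lemma 1.4.11]{BO}, in any such representation every state of $Q$ is a weak$^*$ limit of the vector states of an orthonormal sequence.

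Let $X$ be the Polish space of pure states of $Q$, and let $\pi_\varphi$ be the GNS representation of $\varphi$. The following facts are standard, and we include the argument for completeness.

\begin{lem}\label{baire}
The set of $\varphi\in X$ with $\pi_\varphi$ faithful on $Q$ is comeager. Every unitary equivalence class in $X$ is meager, and every comeager subset of $X$ meets $\cc$ classes.
\end{lem}

\begin{proof}
For $0\neq b\in Q$ the set $\{\varphi:\|\pi_\varphi(b)\|>\|b\|/2\}$ is open, and it is dense because it contains the vector states of $\pi_0$. Intersecting over a countable dense set of $b$ gives the first claim.

By Kadison's transitivity theorem, the equivalence relation is covered by the closed sets $\{(\varphi,\varphi'):\|\varphi'-\varphi\circ\Ad u\|\leq1/2\}$, where $u$ runs through a countable dense set of unitaries. By Glimm's lemma and \eqref{statedist}, each nonempty open subset of $X$ contains two states at distance $2$. So $X$ is perfect, and the relation and all its classes are meager. Mycielski's theorem \cite[Theorem 19.1]{Ke} says that a comeager subset of $X\times X$ contains all pairs of distinct points of some Cantor set. For a comeager $Y\subseteq X$, apply it to the set of inequivalent pairs in $Y\times Y$.
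\end{proof}

Fix pairwise inequivalent faithful irreducible representations $\sigma_k$ of $Q$ on spaces $\HH_k$, $k\geq1$. Choose unit vectors $\xi_k\in\HH_k$ so that every state of $Q$ is the limit of a subsequence of $\omega_k:=\omega_{\sigma_k,\xi_k}$. Let $e_k\in\tilde A$ peak at $\omega_k$, let $p_k$ be the projection onto $\C\xi_k$, and let $\Lambda_k$ be the spectrum of the image of $e_k$ in $Q$. The kernel of $\sigma_k(1-e_k)$ is $\C\xi_k$, and $p_k\notin\sigma_k(\tilde A)$. Hence $1$ is an accumulation point of $\Lambda_k$.

\begin{defin}
A representation is called {\it regular} if it is a faithful irreducible representation of $Q$ and is not equivalent to any $\sigma_k$.
\end{defin}

\subsection{Construction of the derivation}
Fix any faithful nondegenerate representation $\rho_0$ of $A$ on a separable Hilbert space, and put $\rho_1=\rho_0\oplus\bigoplus_k\sigma_k$. In the space of $\rho_1$ choose increasing finite sets $Z_k$ with dense union and with $\xi_k\in Z_k$. Let $\{a_j\}$ be a dense sequence in $A$.

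We construct positive elements $y_k\in M$, and their partial sums, of the form:
\begin{equation}\label{ydef}
y_k=\sum_is_{k,i}\,g_k(e_k)\,s_{k,i}^*,\qquad x_k=y_1+\cdots+y_k,\qquad x_0=0.
\end{equation}
Here the first sum is finite, $s_{k,i}\in A$, and $g_k$ is admissible. By Lemma \ref{excision}(i), $y_k\in R_\tau$ for every irreducible $\tau$ not equivalent to $\sigma_k$.

Suppose $y_1,\ldots,y_{k-1}$ are given. The set
\[F_k=\big\{\Ad e^{isx_{k-1}}(b):\ |s|\leq k,\ b\in\{a_1,\ldots,a_k,y_1,\ldots,y_{k-1}\}\big\}\]
is a norm compact subset of $R_{\sigma_k}$. The compact operators have an approximate unit of positive finite rank contractions which is quasicentral for any given separable algebra \cite{Ar}. So there is a finite rank operator $0\leq h_k\leq1$ on $\HH_k$ with:
\begin{equation}\label{hk}
\max_{b\in F_k}\|[h_k,\sigma_k(b)]\|<2^{-k},\qquad\max_{|s|\leq1}\|(1-h_k)\sigma_k(e^{isx_{k-1}})\xi_k\|<2^{-k}.
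\end{equation}
By Kadison's transitivity theorem, choose $s_{k,i}\in A$ such that:
\[h_k=\sum_i\sigma_k(s_{k,i})\,p_k\,\sigma_k(s_{k,i})^*.\]
We take $g_k$ to be an admissible function that vanishes on $[0,1-1/m]$ and takes each of the values $0$ and $1$ along a sequence in $\Lambda_k\setminus\{1\}$ converging to $1$. The integer $m$ is chosen so large that:
\begin{align}
\|[y_k,b]\|&\leq2^{-k}\quad\textrm{for }b\in F_k,\label{comm}\\
\|\rho_1(y_ke^{isx_{k-1}})\zeta\|&\leq2^{-k}\quad\textrm{for }\zeta\in Z_k,\ |s|\leq k.\label{small}
\end{align}
To see that this is possible, note that as $m\to\infty$ the candidates for $y_k$ are uniformly bounded and tend to zero strongly. The convergence is uniform on compact sets of vectors, which gives \eqref{small}. Lemma \ref{excision}(ii) bounds the upper limit of $\|[y_k,b]\|$ by $\|[h_k,\sigma_k(b)]\|$, and compactness of $F_k$ gives \eqref{comm}. This completes the induction.

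Let $D\subseteq M$ be the C$^*$-algebra generated by $\tilde A$ and all $y_k$. Then:
\begin{equation}\label{DR}
D\subseteq R_\pi\quad\textrm{for every regular }\pi.
\end{equation}
By \eqref{comm}, the formula $b\mapsto\lim_k[x_k,b]$ defines an approximately inner derivation on a dense subalgebra of $D$. By \eqref{duh2} and \eqref{comm}, for each real $t$ the limit
\[\alpha_t(b)=\lim_{k\to\infty}\Ad e^{itx_k}(b)\]
exists in norm for the generators $a_j,y_j$, and hence for all $b\in D$. The maps $\alpha_t$ form a group of automorphisms of $D$. We put:
\[A_t=\alpha_t(A).\]
Similarly, \eqref{duh1} and \eqref{small} give:
\begin{equation}\label{strong}
\|\rho_1(e^{itx_k}-e^{itx_{k-1}})\zeta\|\leq|t|\,2^{-k}\quad\textrm{for }\zeta\in Z_k,\ |t|\leq k.
\end{equation}
Thus $\rho_1(e^{itx_k})$ converges strongly, uniformly for bounded $t$, to a strongly continuous unitary group.

\subsection{Properties of the perturbed algebras}
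From now on $0<t<1/2$. The elements $y_k$ are singular in different representations, so their distances from $A$ do not add up. This is the content of the next proof.

\begin{prop}\label{dist}
We have $d_{cb}(A,A_t)\leq t$. For every nondegenerate representation $\tau$ of $A$, the algebras $\tau(A)$ and $\tau(A_t)$ have the same weak closure.
\end{prop}

\begin{proof}
We check condition (ii) of Lemma \ref{close}. Let $f_m:[0,1]\to[0,1]$ be continuous, with $f_m=0$ on $[0,1-1/m]$ and $f_m(1)=1$, and put:
\[r_{j,m}=\sum_is_{j,i}\,(f_mg_j)(e_j)\,s_{j,i}^*\geq0.\]
The function $(1-f_m)g_j$ is continuous, so $y_j-r_{j,m}\in A$. Also $r_{j,m}\to0$ strongly as $m\to\infty$, so $\|\sigma_l(r_{j,m})h_l\|\to0$ for each $l$. Lemma \ref{excision}(ii) gives:
\[\limsup_{m\to\infty}\|b\,r_{j,m}\|\leq\|\sigma_j(b)h_j\|,\qquad b\in R_{\sigma_j}.\]
This applies to $b=1$, and to $b=r_{i,n}$ with $i\neq j$.

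Given $k$ and $\epsilon>0$, we can therefore choose $r_j=r_{j,m_j}$ successively for $j=1,\ldots,k$, so that:
\[\|r_j\|\leq1+\epsilon,\qquad\|\sigma_l(r_j)h_l\|<\epsilon\ \ (j<l\leq k),\qquad\|r_ir_j\|<\epsilon\ \ (i<j).\]
The positive element $r=r_1+\cdots+r_k$ satisfies $x_k-r\in A$ and $r^2\leq(1+\epsilon)r+k^2\epsilon$. The resulting bound on $\|r\|$ tends to $1$ as $\epsilon\to0$. Lemma \ref{close} gives the first claim.

The weak closure of $\tau(A_t)$ is a closed subspace of $\tau(A)''$. By Kaplansky's density theorem and weak compactness, every contraction in $\tau(A)''$ is within $t<1$ of this subspace. By Riesz's lemma the two coincide.
\end{proof}

\begin{prop}\label{apply}
Let $\pi$ be regular and let $\xi\in\HH_\pi$ be any unit vector. Then $\pi(A)$, $\pi(A_t)$ and $\xi$ satisfy the hypotheses of Proposition \ref{obstruction} with $\lambda=e^{it}$.
\end{prop}

\begin{proof}
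Both algebras are irreducible by Proposition \ref{dist}. If a ucp map $\Phi$ fixes $\pi(A)$, then $\Phi\circ\pi=\pi$ on $D$ by \eqref{DR}. This proves (a).

We now construct $\Psi_k^\pm$. Fix $k$, write $G=g_k(e_k)$, and put $\epsilon^+=1$, $\epsilon^-=0$. The spectrum of $\pi(e_k)$ is $\Lambda_k$. It contains a sequence tending to $1$ at whose points $g_k$ is continuous and equal to $\epsilon^\pm$. Take unit vectors in the spectral subspaces of sufficiently small intervals around those points. A cluster point $\psi^\pm$ of their vector states on $\BB(\HH_\pi)$ satisfies:
\[\psi^\pm(\pi(e_k))=1,\qquad\psi^\pm(\pi(G))=\psi^\pm(\pi(G^2))=\epsilon^\pm.\]
Since $e_k$ peaks at $\omega_k$, formula \eqref{compress} provides ucp maps $\Psi_k^\pm:\BB(\HH_\pi)\to\BB(\HH_k)$ with $\psi^\pm=\omega_{\xi_k}\circ\Psi_k^\pm$, such that $\Phi^\pm:=\Psi_k^\pm\circ\pi$ equals $\sigma_k$ on $\tilde A$.

Because $G(1-e_k)\in\tilde A$, the self-adjoint operator $\Phi^\pm(G)-\sigma_k(G)$ vanishes on the range of $\sigma_k(1-e_k)$, which is dense in $\xi_k^\perp$. The same is true for $G^2$. As $\sigma_k(G)\xi_k=0$, we obtain:
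\[\Phi^\pm(G)=\sigma_k(G)+\epsilon^\pm p_k,\qquad\Phi^\pm(G^2)=\sigma_k(G)^2+\epsilon^\pm p_k=\Phi^\pm(G)^2.\]
So $G$ is in the multiplicative domain of $\Phi^\pm$, and $\Phi^\pm(y_k)=\sigma_k(y_k)+\epsilon^\pm h_k$. All other $y_j$ belong to $R_{\sigma_k}$. It follows that $\Phi^\pm$ are homomorphisms on $D$, that $\Phi^-=\sigma_k$ on $D$, and that:
\[\Phi^+(x_n)=X_n+h_k\quad\textrm{for }n\geq k,\quad\textrm{where }X_n=\sigma_k(x_n).\]

Next we construct $w_k$. The unitaries $W_n(s)=e^{is(X_n+h_k)}e^{-isX_n}$ solve:
\[W_n'(s)=iW_n(s)\,e^{isX_n}h_ke^{-isX_n},\qquad W_n(0)=1.\]
In particular $W_n(t)-1$ is compact. Since $h_k$ has finite rank, \eqref{strong} shows that the coefficients $e^{isX_n}h_ke^{-isX_n}$ converge in norm, uniformly for $|s|\leq1$. Hence $W_n(t)$ converges in norm to a unitary $w_k$ with $w_k-1$ compact. For $a\in A$ and $n\geq k$ we have:
\[\Phi^+(\Ad e^{itx_n}(a))=W_n(t)\,\sigma_k(\Ad e^{itx_n}(a))\,W_n(t)^*.\]
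In the limit, $\Phi^+=\Ad w_k\circ\Phi^-$ on $A_t$. Since $\sigma_k(A_t)$ is irreducible by Proposition \ref{dist}, condition (b) holds.

Using \eqref{duh1}, and then \eqref{hk} and \eqref{strong}, we estimate:
\[\begin{aligned}
\|W_n(t)\xi_k-e^{it}\xi_k\|&=\|(e^{-itX_n}-e^{-it(X_n+h_k-1)})\xi_k\|\\
&\leq\sup_{|s|\leq1}\|(1-h_k)e^{isX_n}\xi_k\|\leq2^{-k}+\sum_{j\geq k}2^{-j}.
\end{aligned}\]
Thus $\|w_k\xi_k-e^{it}\xi_k\|\to0$.

Unit vectors chosen in the nonzero spectral subspaces of $\sigma_k(e_k)$ for $[1-1/m,1)$ tend weakly to zero as $m\to\infty$, and their states tend to $\omega_k$. As $w_k-1$ is compact, one of them, $\eta_k$, satisfies $\|w_k\eta_k-\eta_k\|<1/k$ and has its state within $1/k$ of $\omega_k$ in a fixed metric for the weak$^*$ topology. This gives (d). Passing to a subsequence along which $\omega_k\to\omega_{\pi,\xi}$ gives (c).
\end{proof}

\section{Unitary implementations}

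This section contains the main results. We ask first whether the passage from $A$ to $A_t$ can be implemented near the identity, then whether it can be implemented at all, and finally we treat algebras of type I.

\subsection{Separable Hilbert spaces}

\begin{theo}\label{far}
Let $A$ be a separable C$^*$-algebra, not of type I, acting on a separable Hilbert space. There is a self-adjoint operator $H$ affiliated with $A''$ such that, for $0<t<1/2$:
\[d_{cb}(A,e^{itH}Ae^{-itH})\leq t,\]
while every isomorphism $\theta$ of $A$ onto $e^{itH}Ae^{-itH}$ satisfies:
\[\sup_{\|a\|\leq1}\|\theta(a)-a\|=2.\]
\end{theo}

\begin{proof}
We may assume that $A$ acts nondegenerately, and take its given representation as $\rho_0$ in Section 4. By \eqref{strong} and Stone's theorem, $\rho_0(e^{itx_k})$ converges strongly to $e^{itH}$, with $H$ affiliated with $A''$. Then $\rho_0\circ\alpha_t=\Ad e^{itH}\circ\rho_0$. So $\rho_0$ is injective on $A_t$, and the distance estimate follows from Proposition \ref{dist}.

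Suppose the last assertion fails. Then there is an isomorphism $\theta:A\to A_t$ with $\|\rho_0\circ\theta-\rho_0\|<2$. Let $\pi$ be regular. By Arveson's extension theorem there is a ucp map $\Phi$ with $\Phi\circ\rho_0=\pi$ on $\tilde A$, and by \eqref{DR} this equality holds on $D$. Hence $\|\pi\circ\theta-\pi\|<2$ on $A$. The unitary given by \eqref{nearrep} now contradicts Propositions \ref{obstruction} and \ref{apply}.
\end{proof}

Taking for $A$ the CAR algebra gives a negative answer to the question of Phillips and Raeburn.

\subsection{Nonseparable Hilbert spaces}
We keep the notation of Section 4, and write $\hat A$ for the set of equivalence classes of irreducible representations of $A$. By Proposition \ref{dist}, an isomorphism $\theta:A\to A_t$ defines a map:
\[\hat\theta:\hat A\to\hat A,\qquad\hat\theta(\pi)=\pi\circ\theta.\]

\begin{prop}\label{moved}
For every isomorphism $\theta:A\to A_t$, the map $\hat\theta$ is injective and moves $\cc$ points of $\hat A$.
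\end{prop}

\begin{proof}
If $\pi\circ\theta$ and $\pi'\circ\theta$ are equivalent, then $\pi$ and $\pi'$ have vector states that agree on $A_t$. On $A$ these states are at distance at most $2t<2$, so $\pi$ and $\pi'$ are equivalent. This proves injectivity.

Let $X'$ be the set of $\varphi\in X$ with $\pi_\varphi$ regular. It is comeager by Lemma \ref{baire}. By the same lemma, it suffices to show that the set
\[E=\{\varphi\in X':\ \hat\theta(\pi_\varphi)=\pi_\varphi\}\]
is meager. For a unitary $u\in\tilde A$ let $\theta_u=\theta\circ\Ad u$, which is again an isomorphism of $A$ onto $A_t$, and put:
\[E_u=\{\varphi\in X':\ \|\varphi\circ\theta_u-\varphi\|_{A^*}\leq1\}.\]
By Kadison's transitivity theorem, $E$ is covered by the sets $E_u$ with $u$ in a countable dense set of unitaries.

For $x\in D$ the function $\varphi\mapsto\varphi(x)$ is continuous on $X'$. Indeed, if $\varphi_n\to\varphi$ in $X'$, then every cluster point of $\varphi_n$ in the state space of $M$ agrees with $\varphi$ on $D$, by \eqref{unique} and \eqref{DR}. Consequently $E_u$ is relatively closed in $X'$.

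Suppose that some $E_u$ is not nowhere dense in $X$. Then there is an open set $O$ of states of $Q$ with $\emptyset\neq O\cap X'\subseteq E_u$. Take $\varphi\in O\cap X'$ and $\pi=\pi_\varphi$. The pure states $\varphi\circ\theta_u$ and $\varphi$ are at distance less than $2$, so $\pi\circ\theta_u=\Ad v\circ\pi$ for a unitary $v$. Every vector state $\omega_{\pi,\zeta}$ lies in $X'$. If it also lies in $O$, then it belongs to $E_u$, and \eqref{statedist} gives:
\[|\langle v\zeta,\zeta\rangle|^2\geq3/4.\]
This contradicts Propositions \ref{obstruction} and \ref{apply}. Hence $E$ is meager.
\end{proof}

There are only $\cc$ isomorphisms to consider, so we can defeat all of them by a transfinite recursion, as in Bernstein's construction of a nonmeasurable set.

\begin{theo}\label{nonconj}
Let $A$ be a separable C$^*$-algebra not of type I. There is a faithful representation $\rho$ of $A$, on a Hilbert space of dimension $\cc$, such that for every $0<t<1/2$:
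\begin{enumerate}[(i)]
\item $\rho(A_t)$ is isomorphic to $A$ and has the same weak closure as $\rho(A)$,
\item $d_{cb}(\rho(A),\rho(A_t))\leq t$,
\item no unitary $u$ satisfies $u\rho(A)u^*=\rho(A_t)$.
\end{enumerate}
\end{theo}

\begin{proof}
Choose a countable set $S_0\subseteq\hat A$ whose direct sum is faithful. By separability there are $\cc$ pairs $(t,\theta)$, where $0<t<1/2$ and $\theta:A\to A_t$ is an isomorphism. List them as $(t_\nu,\theta_\nu)$, with $\nu$ running through the ordinals less than $\cc$.

Choose $\pi_\nu\in\hat A$ recursively so that $\hat\theta_\nu(\pi_\nu)\neq\pi_\nu$ and:
\[\pi_\nu\notin\{\pi_\mu,\ \hat\theta_\mu(\pi_\mu):\mu<\nu\},\qquad\hat\theta_\nu(\pi_\nu)\notin S_0\cup\{\pi_\mu:\mu<\nu\}.\]
This is possible by Proposition \ref{moved}: there are $\cc$ candidates, and since $\hat\theta_\nu$ is injective the displayed conditions exclude fewer than $\cc$ of them. Put:
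\[S=S_0\cup\{\pi_\nu:\nu<\cc\},\qquad\rho=\bigoplus_{\pi\in S}\pi.\]
By construction $\hat\theta_\nu(\pi_\nu)\notin S$ for every $\nu$.

The representation $\rho$ is faithful on $A$. It is also faithful on $A_t$. Otherwise take $b\in A_t$ of norm one with $\rho(b)=0$, and $a\in A$ with $\|a-b\|<1/2$. Then $\|a\|=\|\rho(a-b)\|<1/2$, which forces $\|b\|<1$. Now (i) and (ii) follow from Proposition \ref{dist}.

If $u\rho(A)u^*=\rho(A_t)$, then $\rho\circ\theta=\Ad u\circ\rho$ for an isomorphism $\theta:A\to A_t$, and $(t,\theta)=(t_\nu,\theta_\nu)$ for some $\nu$. The irreducible subrepresentation $\pi_\nu\circ\theta_\nu$ of $\rho\circ\theta$ is then equivalent to a subrepresentation of $\rho$. So $\hat\theta_\nu(\pi_\nu)\in S$, a contradiction.
\end{proof}

\subsection{Algebras of type I}
For these algebras, unitary equivalence can be read off from the ideals. By the {\it support} of a C$^*$-algebra of operators we mean the unit of its weak closure. The next lemma is a form of the classical multiplicity theory that requires no separability.

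\begin{lem}\label{typeI}
Let $A$ be of type I, let $\mathcal M\subseteq\BB(\HH)$ be a von Neumann algebra, and let $\tau_1,\tau_2:A\to\mathcal M$ be homomorphisms with weakly dense images. Suppose that for every ideal $I$ of $A$, the algebras $\tau_1(I)$ and $\tau_2(I)$ have the same support $z(I)$. Then $\tau_2=\Ad u\circ\tau_1$ for a unitary $u\in\mathcal M$.
\end{lem}

\begin{proof}
The hypotheses pass to central summands of $\mathcal M$. By a maximality argument it is enough to find a nonzero central summand on which the conclusion holds. Both kernels equal the largest ideal with $z(I)=0$, so we may assume that $\tau_1,\tau_2$ are faithful.

Being of type I, $A$ contains a nonzero commutative hereditary subalgebra $C=C_0(Y)$, see \cite[Section 6.1]{P}. For an open set $O\subseteq Y$, let $I_O$ be the ideal of $A$ generated by $C_0(O)$. The supports $q_i$ of $\tau_i(C)$ are abelian projections of $\mathcal M$ with the same central support $z=z(I_Y)$. Hence there is a $w\in\mathcal M$ with $w^*w=q_1$ and $ww^*=q_2$.

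Since $CAC\subseteq C$, we have $CI_OC\subseteq C_0(O)$. So the support of $\tau_i(C_0(O))$ is $q_iz(I_O)$. For $0\leq c\in C$, $s\geq0$ and $O=\{c>s\}$, this support is the spectral projection of $\tau_i(c)$ for $(s,\infty)$. As $z(I_O)$ is central, we conclude that:
\[w^*\tau_2(c)w=\tau_1(c),\qquad c\in C.\]
If $x,y\in AC$ then $y^*x\in C$. Therefore the formula
\[u\,\tau_1(x)\zeta=\tau_2(x)w\zeta,\qquad x\in AC,\ \zeta\in\HH,\]
preserves inner products, and defines a unitary of $z\HH$. This unitary commutes with $\mathcal M'z$, so it belongs to $\mathcal Mz$, and it intertwines $\tau_1$ and $\tau_2$ there.
\end{proof}

We need the following known results. The first is \cite[Theorem 5.4]{CSSWW}. The others are collected in \cite[Section 2]{CSSWW}, where the statements on nuclearity and injectivity are taken from \cite{Ch}.
\begin{enumerate}[(P1)]
\item If $A,B$ act on a separable Hilbert space, $A$ is separable and nuclear, and $d(A,B)<10^{-11}$, then $uAu^*=B$ for a unitary $u\in(A\cup B)''$.
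\item If $A$ is separable and nuclear and $d(A,B)<1/101$, then $B$ is separable and nuclear.
\item If $A,B$ are C$^*$-subalgebras of a unital C$^*$-algebra, each with a unit, and $d(A,B)<\gamma<1/4$, then their units are conjugate by a unitary $u$ of that algebra with $\|u-1\|<2\sqrt2\gamma$.
\item Injective von Neumann algebras with the same unit, at distance less than $\gamma<1/8$, are conjugate by a unitary $u$ with $\|u-1\|\leq12\gamma$ in the von Neumann algebra they generate.
\end{enumerate}

\begin{theo}\label{positive}
Let $A,B$ be C$^*$-algebras on an arbitrary Hilbert space $\HH$. If $A$ is separable and of type I, and $d(A,B)<10^{-14}$, then $uAu^*=B$ for a unitary $u\in(A\cup B)''$.
\end{theo}

\begin{proof}
Put $\gamma=10^{-14}$. By (P2) both algebras are separable and nuclear, so their weak closures are injective. By Kaplansky's density theorem these closures are at distance less than $\gamma$. Conjugating $B$ by a unitary from (P3), we make their units equal, with $d(A,B)<7\gamma$. We restrict to the range of this unit, extending unitaries by the identity on its complement. Conjugating again by a unitary from (P4), we may assume that:
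\[A''=B''=\mathcal M,\qquad d(A,B)<175\gamma<10^{-11}.\]

For an ideal $I$ of $A$ or of $B$ let $z(I)$ be its support, a central projection of $\mathcal M$. Primitive ideal spaces of separable algebras are second countable. So each of $A$ and $B$ has a countable family of ideals, which we call basic, such that every ideal is a closed sum of basic ones. Let $C\subseteq\mathcal M$ be the separable C$^*$-algebra generated by $A$, $B$ and the supports of all basic ideals.

Choose countably many vectors $\zeta_n$ which together separate $C$, and let $\HH_0$ be the closed span of the sets $A\zeta_n$. This space is separable and invariant under $\mathcal M$, and $C$ acts faithfully on it. By (P1), a unitary $u_0\in\mathcal M|_{\HH_0}$ conjugates $A|_{\HH_0}$ onto $B|_{\HH_0}$. It induces an isomorphism $\theta:A\to B$.

Let $I$ be a basic ideal of $A$. Since $u_0$ commutes with the restriction of $z(I)$, the subset $\theta(I)(1-z(I))$ of $C$ vanishes on $\HH_0$, and so it is zero. Thus $z(\theta(I))\leq z(I)$. Taking sums, this holds for every ideal of $A$. In the same way $z(\theta^{-1}(J))\leq z(J)$ for every ideal $J$ of $B$. Hence $z(\theta(I))=z(I)$ for all $I$, and by Lemma \ref{typeI} the isomorphism $\theta$ is implemented by a unitary of $\mathcal M$.
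\end{proof}

Theorems \ref{nonconj} and \ref{positive} together give the classification.

\begin{theo}\label{main}
A separable C$^*$-algebra is Kadison-Kastler stable if and only if it is of type I.
\end{theo}

For example, the only stable simple separable algebras in this sense are the matrix algebras and $\mathcal K$. The Bunce-Deddens and Bunce-Deddens-Toeplitz algebras of \cite{KMRSW} are Kadison-Kastler stable exactly when $N$ is finite.

Two related questions are not decided here. One is which nonnuclear algebras are conjugate to their neighbors when only separable Hilbert spaces are allowed. The other is which type I algebras always admit a conjugating unitary near the identity; by \cite{J}, not all of them do.

\end{document}
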